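\documentclass[a4paper,notitlepage,reqno]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsthm,mathtools,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hX}{\widehat X}
\newcommand{\hD}{\widehat D}
\newcommand{\nn}{\mathbf n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hmeas}{\mathfrak h}

\title{Unweighted Rellich Inequalities at Characteristic Points:\\
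Quantum Confinement and Harmonic Measure\\ for H\"ormander Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an unweighted Rellich inequality for every sub-Laplacian of H\"ormander type on every bounded Lipschitz domain: a Dirichlet solution with bounded right-hand side has horizontal energy $O(\eps)$ in the boundary layer of width $\eps$. Nothing is assumed on the step, on the rank, or on the characteristic set. The proof lifts the vector fields to a space in which a non-horizontal translation commutes with them up to a controlled error. We give two applications. First, on every bounded smooth domain the potential $\kappa/\delta_{cc}^2$, $\kappa\ge0$, makes the sub-Laplacian essentially self-adjoint if and only if $\kappa\ge3/4$, although the unweighted Hardy constant can be arbitrarily small. The same theorem removes the non-characteristic assumption from quantum confinement for Popp's measure. Second, on every bounded Lipschitz domain harmonic measure and horizontal perimeter are mutually absolutely continuous, and the Poisson kernel is square integrable for surface measure. The exponent $2$ is optimal among smooth domains of the Heisenberg group.
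\medskip

\noindent\textbf{Keywords:} Hardy and Rellich inequalities; sub-Laplacian; characteristic points; inverse-square potentials; essential self-adjointness; harmonic measure.

\noindent\textbf{2020 Mathematics Subject Classification:} Primary 35H20; Secondary 26D10, 31B25, 47B25, 53C17.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded smooth domain and let $d$ be the distance from its boundary. Much of the boundary theory of the Laplacian rests on two inequalities. The first is Hardy's,
\begin{equation}\label{eq:hardy-eucl}
\int_\Omega|\nabla u|^2\dd x+C\int_\Omega u^2\dd x\ge\frac14\int_\Omega\frac{u^2}{d^2}\dd x,\qquad u\in C_c^\infty(\Omega).
\end{equation}
Its constant governs the operator $-\Delta+\kappa/d^2$, which is essentially self-adjoint on $C_c^\infty(\Omega)$ exactly when $\kappa+\frac14\ge1$, see \cite{RS,NN}. In that case a quantum particle stays in $\Omega$ with no boundary condition imposed. The same constant controls the boundary decay of eigenfunctions and the stability of eigenvalues \cite{Davies}. The second inequality is Rellich's,
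\begin{equation}\label{eq:rellich-eucl}
\int_{\partial\Omega}|\nabla u|^2\dd\sigma\le C\int_\Omega|\Delta u|^2\dd x,\qquad u|_{\partial\Omega}=0 .
\end{equation}
It survives on Lipschitz domains, and Jerison and Kenig \cite{JK} derived from it Dahlberg's theorem \cite{Dahlberg} that harmonic measure has an $L^2$ density.

In sub-Riemannian geometry such inequalities acquire a degenerate weight. The model is the inequality of Garofalo and Lanconelli \cite{GL} on the Heisenberg group,
\[
\int_{\mathbb H^n}|\nabla_{\mathbb H}u|^2\ge\Big(\frac{Q-2}2\Big)^2\int_{\mathbb H^n}\frac{u^2}{\rho^2}\,|\nabla_{\mathbb H}\rho|^2 ,
\]
where $\rho$ is the Kor\'anyi gauge and $Q=2n+2$. D'Arca, Fanelli, Franceschi and Prandi \cite{DFFP} point to the weight $|\nabla_{\mathbb H}\rho|^2$ as the obstacle to proving self-adjointness through Hardy's inequality (compare \cite{ABFP}). They remove it, with explicit constants, by trading the non-horizontal Euler field for a horizontal one. An earlier version with an unspecified constant is in \cite{BCX}. Removing the weight has a cost: for the Carnot--Carath\'eodory distance the best constant is smaller than $(Q-2)^2/4$, see \cite{FP}.

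On a boundary the cost is much higher. There the weight vanishes at the \emph{characteristic points}, where all horizontal directions are tangent. If one removes it and writes \eqref{eq:hardy-eucl} with the Carnot--Carath\'eodory distance $\delta_{cc}$ from $\partial\Omega$, the best constant can be arbitrarily small for smooth domains of $\mathbb H^1$ (Proposition~\ref{prop:heis}). Solutions of the Dirichlet problem are in general not Lipschitz at such points \cite{Jerison}.

For these reasons the general results in the literature exclude characteristic points or restrict the geometry around them. Boscain and Laurent \cite{BL} conjectured that the intrinsic sub-Laplacian is essentially self-adjoint on the region where the structure is equiregular. Prandi, Rizzi and Seri \cite{PRS} and Franceschi, Prandi and Rizzi \cite{FPR} proved this by means of Hardy inequalities, under a regularity condition on the measure and for singular hypersurfaces without characteristic points. The difficulty caused by these points is discussed in \cite{FPR2} and \cite[Chapter~5]{GM}. For harmonic measure, non-characteristic boundaries are treated in \cite{BKS}. Capogna, Garofalo and Nhieu \cite{CGN1,CGN2} obtained mutual absolute continuity on smooth domains that are non-tangentially accessible and satisfy a uniform outer ball condition. Orponen and Villa \cite{OV} solved the $L^2$ Dirichlet problem on flag domains of $\mathbb H^1$.

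We show here that, in contrast with \eqref{eq:hardy-eucl}, inequality \eqref{eq:rellich-eucl} has an unweighted counterpart of the Euclidean order for all H\"ormander vector fields and all Lipschitz domains. This is enough to treat both problems with arbitrary characteristic sets.

\subsection{Techniques}

Let $\Delta=-\sum X_i^*X_i$ on $\R^n$, and let $T$ be a vector field. If $u$ is smooth up to the boundary and vanishes there, then
\[
\int_{\partial\Omega}|Xu|^2\langle T,\nn\rangle\dd\sigma
=\int_\Omega\Big(2\,\Delta u\;Tu+2\sum_iX_iu\,[X_i,T]u-|Xu|^2\Div T\Big)\dd x ,
\]
where $\nn$ is the outer normal; see \cite{GV} for Carnot groups. When $T$ is horizontal, the weight $\langle T,\nn\rangle$ vanishes at characteristic points. An unweighted estimate therefore needs a non-horizontal $T$. On a group one can take $T$ right-invariant, but in general the energy does not control $[X_i,T]u$.

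Our solution is to make the multiplier $T=\eta\cdot\nabla_x$ one of the variables. We let $X_i$ move the two points $x$ and $x-\eps\eta$ simultaneously, which gives
\[
X_i(x)\cdot\nabla_x+\frac{X_i(x)-X_i(x-\eps\eta)}{\eps}\cdot\nabla_\eta .
\]
The translation $x\mapsto x-\eps\eta$ commutes with this field up to $O(\eps)\nabla_\eta$. Derivatives in $\eta$ are tangent to the boundary and can be estimated. A singular potential keeps $\eta$ among the directions that point into $\Omega$. Averaging over $\eta$ then produces an approximate solution of the original problem, which can be moved off the $\eps$-layer at an energy cost $O(\eps)$.

The bracket condition is not used in this construction. Its constants are therefore stable under \emph{isotropic} blow-ups, and we use this to bound harmonic measure from below. The construction also works for measures that blow up at the boundary.

Several ingredients are borrowed. Comparing a minimizer with its one-sided translates is Savar\'e's method for elliptic equations in Lipschitz domains \cite{Savare,SS}. The doubled fields generate the two-point motion of a stochastic flow \cite{Kunita}, and adding variables to gain symmetry goes back to Rothschild and Stein \cite{RoSt}. Lemma~\ref{lem:agmon} adapts the Agmon--Hardy argument of \cite{NN,PRS,FPR}.

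\subsection{Main results}

Let $N$ be a connected smooth manifold of dimension $n$, and let $X_1,\dots,X_m$ be smooth vector fields such that
\begin{equation}\label{eq:H}\tag{H}
\mathrm{Lie}(X_1,\dots,X_m)|_q=T_qN\qquad\text{for all }q\in N .
\end{equation}
The rank and the step may vary. We write $Xu=(X_1u,\dots,X_mu)$ and $\nabla_Xu=\sum_i(X_iu)X_i$. A smooth positive measure $\omega$ on an open set $U$ defines the sub-Laplacian $\Delta=\Div_\omega\nabla_X$ and the space $W(U)$ with norm
\[
\|u\|_W^2=\int_U(|Xu|^2+u^2)\dd\omega .
\]
The closure of $C_c^\infty(U)$ in $W(U)$ is denoted by $W_0(U)$. We also fix an auxiliary Riemannian metric on $N$.

\begin{definition}
A \emph{Lipschitz domain} is a connected, relatively compact open set $\Omega\ne N$ which, near each boundary point and in some smooth chart, is the region above the graph of a function that is Lipschitz in the Euclidean sense. We denote by $d$, $\sigma$ and $\nn$ the Riemannian distance from $\partial\Omega$, the surface measure and the unit normal, and we set
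\[
\Omega_\eps=\{q\in\Omega:d(q)>\eps\},\qquad |X\nn|^2=\sum_i\langle X_i,\nn\rangle^2,\qquad \sigma_X=|X\nn|\,\sigma .
\]
Thus $\sigma_X$ is the horizontal perimeter and $\{|X\nn|=0\}$ is the characteristic set.
\end{definition}

\begin{theorem}[Unweighted Rellich inequality]\label{thm:main}
Let $\omega$ be smooth and positive on $N$, and let $\Omega$ be a Lipschitz domain. There is $C>0$ such that, for all $\eps>0$ and all $u\in W_0(\Omega)$ with $\Delta u\in L^\infty(\Omega)$,
\begin{equation}\label{eq:main}
\int_{\Omega\setminus\Omega_\eps}|Xu|^2\dd\omega\ \le\ \inf_{k\in C_c^\infty(\Omega_\eps)}\int_\Omega|X(u-k)|^2\dd\omega\ \le\ C\eps\,\|\Delta u\|_\infty^2 .
\end{equation}
\end{theorem}

The order $\eps$ is optimal already for the Euclidean ball. A first consequence is that the Dirichlet eigenvalues $\mu_j$ of $-\Delta$ are stable at the Euclidean rate.

\begin{corollary}\label{cor:eigen}
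In the setting of Theorem~\ref{thm:main}, for each $j$ and all small $\eps>0$ one has $0\le\mu_j(\Omega_\eps)-\mu_j(\Omega)\le C_j\eps$.
\end{corollary}

Our next result concerns quantum confinement. Let $\cZ\subset N$ be a smooth compact embedded hypersurface without boundary, and let $M$ be a union of components of $N\setminus\cZ$. We assume that $M$ is relatively compact, or that $N$ is complete for the Carnot--Carath\'eodory metric. Here $d$ and $\delta_{cc}$ are the Riemannian and the Carnot--Carath\'eodory distance from $\cZ$.

\begin{theorem}\label{thm:esa}
Let $\alpha\ge0$. Let $\omega$ be a smooth positive measure on $M$ which, near $\cZ$, equals $d^{-\alpha}$ times a smooth positive measure on $N$. If $V\in L^\infty_{\rm loc}(M)$ satisfies
\begin{equation}\label{eq:V}
V\ge\frac{\kappa_\alpha}{\delta_{cc}^2},\qquad \kappa_\alpha=\max\Big\{0,\,1-\frac{(1+\alpha)^2}4\Big\},
\end{equation}
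then $-\Delta+V$ with domain $C_c^\infty(M)$ is essentially self-adjoint in $L^2(M,\omega)$.
\end{theorem}

The set of characteristic points of $\cZ$ is arbitrary. The cases $\alpha=0$ and $\alpha\ge1$ give the following two statements.

\begin{corollary}\label{cor:34}
Let $\omega$ be smooth and positive on $N$, let $\Omega\ne N$ be a relatively compact smooth domain, and let $\kappa\ge0$. Then $-\Delta+\kappa/\delta_{cc}^2$ is essentially self-adjoint on $C_c^\infty(\Omega)$ if and only if $\kappa\ge3/4$.
\end{corollary}

\begin{corollary}\label{cor:popp}
Let $N$ be a complete sub-Riemannian manifold, equiregular outside a compact embedded hypersurface $\cZ$. Suppose that near $\cZ$ Popp's measure equals $d^{-\alpha}$ times a smooth positive measure, with $\alpha\ge1$. Then the intrinsic sub-Laplacian is essentially self-adjoint on $C_c^\infty(N\setminus\cZ)$.
\end{corollary}

\begin{remark}
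When $\cZ$ has no characteristic points, Corollary~\ref{cor:popp} is due to \cite{FPR}. For a distribution of rank two on a $3$-manifold, Popp's density is a constant multiple of $|\det(X_1,X_2,[X_1,X_2])|^{-1}$ in a local orthonormal frame. Hence the corollary applies on a closed $3$-manifold whenever this determinant vanishes transversally, which is the generic case. Characteristic points cannot always be perturbed away: they must occur if a component of the Martinet surface $\cZ$ is a sphere.
\end{remark}

Finally, let $\Omega$ be a Lipschitz domain and $\omega$ a smooth positive measure on $N$. For $g\in C^\infty(N)$ let $u_g\in g+W_0(\Omega)$ be the solution of $\Delta u_g=0$. By the weak maximum principle, $u_g(q)=\int_{\partial\Omega}g\dd\hmeas_q$ for a probability measure $\hmeas_q$, the \emph{harmonic measure} with pole $q\in\Omega$.

\begin{theorem}\label{thm:dahlberg}
On every Lipschitz domain $\Omega$,
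\begin{equation}\label{eq:dirichlet}
\|u_g\|_{L^1(\Omega)}\le C\Big(\int_{\partial\Omega}g^2\,|X\nn|^2\dd\sigma\Big)^{1/2},\qquad g\in C^\infty(N).
\end{equation}
For every $q\in\Omega$ the measures $\hmeas_q$ and $\sigma_X$ are mutually absolutely continuous, and
\[
\hmeas_q=P_q\,\sigma_X\qquad\text{with}\qquad P_q\in L^2(\partial\Omega,\sigma).
\]
\end{theorem}

\begin{remark}
In particular the characteristic set has zero harmonic measure, although it may have positive surface measure when $\partial\Omega$ is only $C^1$ \cite{Balogh}. If $\partial\Omega$ is smooth, this set is $\sigma$-null \cite{Derridj}, so that $\hmeas_q$ and $\sigma$ are mutually absolutely continuous. Under their geometric hypotheses, \cite{CGN1,CGN2} also obtain scale-invariant reverse H\"older inequalities, which we do not claim. Without such hypotheses the exponent $2$ cannot be raised (Proposition~\ref{prop:heis}).
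\end{remark}

\subsection{Structure of the paper}

Section~\ref{sec:prelim} recalls standard facts and defines the lift. Section~\ref{sec:proof} proves the local estimate behind all three theorems (Proposition~\ref{prop:local}) and deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:eigen}. Section~\ref{sec:appl} contains the applications: quantum confinement in Section~\ref{sec:esa}, harmonic measure in Section~\ref{sec:hm}, and the examples in the Heisenberg group in Section~\ref{sec:heis}.

\section{Preliminaries}\label{sec:prelim}

Functions are real valued. We use freely the following facts, which follow from Friedrichs' mollifier lemma and hold for arbitrary smooth vector fields, see \cite{GN1}. Compactly supported elements of $W(U)$ lie in $W_0(U)$. The space $W_0(U)$ is stable under truncations fixing $0$ and under multiplication by bounded functions with bounded horizontal gradient, with the usual rules of calculus. Its nonnegative elements are limits of nonnegative test functions.

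We set
\[
a_\lambda(u,v)=\int(Xu\cdot Xv+\lambda uv)\dd\omega .
\]
A function $v\in W_{\rm loc}(U)$ is a \emph{$\lambda$-subsolution} in $U$ if $a_\lambda(v,\varphi)\le0$ for all $0\le\varphi\in C_c^\infty(U)$. If $\Delta v\ge F\in L^2_{\rm loc}$, then testing with $\varphi\min\{1,v_+/s\}$ and letting $s\to0$ gives Kato's inequality $\Delta v_+\ge F\mathbf 1_{\{v>0\}}$. Thus the positive part of a $\lambda$-subsolution is a $\lambda$-subsolution, and so is $|v|$ when $\Delta v=(V+\lambda)v$ with $0\le V\in L^\infty_{\rm loc}$.

We need three classical consequences of \eqref{eq:H}, see \cite{Hormander,RoSt,Bony}.
\begin{itemize}
\item[(H1)] If $u,\Delta u\in L^2_{\rm loc}$, then $Xu\in L^2_{\rm loc}$. If $\Delta u=0$ in $\Omega$, then $u$ is smooth and $|u(q)|\le C_q\|u\|_{L^1(\Omega)}$.
\item[(H2)] A nonnegative harmonic function on a connected open set is positive or identically zero.
\item[(H3)] If $\Omega$ is a Lipschitz domain and $\omega$ is smooth on $N$, then $W_0(\Omega)$ embeds compactly in $L^p$ for some $p>2$. Consequently $\|u\|_2\le C\|Xu\|_2$ on $W_0(\Omega)$. By Moser iteration, $\|u\|_\infty\le C\|\Delta u\|_\infty$ on $W_0(\Omega)$, and Dirichlet eigenfunctions are bounded.
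\end{itemize}

\begin{definition}
A \emph{local model} with constants $L,A,\alpha\ge0$ consists of an $L$-Lipschitz function $\gamma:\R^{n-1}\to\R$ with $|\gamma(0)|\le2$, together with smooth vector fields $X_1,\dots,X_m$ and a smooth function $f$ on $\R^n$ whose $C^3(\R^n)$ norms are at most $A$. If $\alpha>0$ we require $\gamma=0$. Writing $x=(x',x_n)$ and $B_r=\{|x|<r\}$, we put
\[
y=x_n-\gamma(x'),\qquad D=B_1\cap\{y>0\},\qquad \omega=y^{-\alpha}e^{f}\dd x .
\]
A constant is \emph{structural} if it depends only on $n,m,L,A,\alpha$. A function $v\in W(D)$ \emph{vanishes on $\{y=0\}$} if $\xi v\in W_0(D)$ for all $\xi\in C_c^\infty(B_1)$.
\end{definition}

Condition \eqref{eq:H} is not part of this definition. The choice $\gamma\equiv-2$, $\alpha=0$ gives $D=B_1$ and describes interior charts.

We now lift a local model. The new variables are $\zeta=(\eta,\tau)\in\R^n\times\R$. Let $\zeta_0=((L+2)e_n,0)$ and
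\[
\theta(x,\zeta)=1-|x|^2-|\zeta-\zeta_0|^2,\qquad \hD=\{(x,\zeta):y(x)>0,\ \theta(x,\zeta)>0\}.
\]
Integrals, scalar products and norms on $\hD$ refer to the measure $\omega\otimes\mathrm d\zeta$. Given $\eps\in(0,1]$, define
\begin{equation}\label{eq:lift}
\hX_i=X_i(x)\cdot\nabla_x+Y_i(x,\zeta)\cdot\nabla_\zeta,\qquad
Y_i=\Big(\frac{X_i(x)-X_i(x-\eps\eta)}\eps,\ -\tau\,(\Div X_i)(x-\eps\eta)\Big),
\end{equation}
where $\Div$ is the Euclidean divergence. The variable $\tau$ is there to ensure that
\begin{equation}\label{eq:divfree}
\Div_\zeta Y_i=0 .
\end{equation}
The first component of $Y_i$ equals $\int_0^1DX_i(x-s\eps\eta)\eta\dd s$. Hence the $C^2$ norm of $Y_i$ on $\R^n\times\{|\zeta-\zeta_0|<1\}$ has a structural bound, independent of $\eps$. We write
\[
\overline G(x)=\int G(x,\zeta)\dd\zeta,\qquad S(x,\zeta)=(x-\eps\eta,\zeta).
\]
The map $S$ preserves Lebesgue measure.

\begin{lemma}\label{lem:lift}
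There is a structural constant $c_0\ge1$ such that the following hold for $G\in C_c^\infty(\hD)$.
\begin{itemize}
\item[\textup{(i)}] $\overline G\in C_c^\infty(D)$ and $X_i\overline G=\overline{\hX_iG}$.
\item[\textup{(ii)}] $|\hX(G\circ S)-(\hX G)\circ S|\le c_0\eps\,|\nabla_\zeta G|\circ S$.
\item[\textup{(iii)}] If $(x,\zeta)\in\hD$, then $y(x+\eps\eta)\ge y(x)+\eps$ and $|\theta(x+\eps\eta,\zeta)-\theta(x,\zeta)|\le c_0\eps$. The density of $\omega$ at $x+\eps\eta$ is at most $1+c_0\eps$ times its value at $x$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:divfree}. For (ii), note that $\hX_i$ applied to the map $x-\eps\eta$ gives exactly $X_i(x-\eps\eta)$. By the chain rule,
\[
\hX_i(G\circ S)=(\hX_iG)\circ S+(Y_i-Y_i\circ S)\cdot(\nabla_\zeta G)\circ S ,
\]
and $|Y_i-Y_i\circ S|\le C\eps$. For (iii), on $\hD$ we have $\eta_n>L+1$, $|\eta'|<1$ and $|\eta|<L+3$. Thus $y(x+\eps\eta)-y(x)\ge\eps(\eta_n-L|\eta'|)\ge\eps$. The other two claims follow because $\theta$ is smooth, $f$ is Lipschitz and $\alpha\ge0$.
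\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The following estimate says that, for large $\lambda$, a subsolution is controlled by $\sqrt\eps$ times the energy of any extension across the $\eps$-layer with zero boundary values.

\begin{proposition}\label{prop:local}
Consider a local model. There are structural constants $\lambda_0,C_0\ge1$ with the following property. Let $\lambda\ge\lambda_0$ and $0\le\phi\in C_c^\infty(B_{1/2})$, and assume that
\[
\text{either}\quad p=1\ \text{ and }\ \alpha=0,\qquad\text{or}\quad p=2\ \text{ and }\ \supp\phi\subset D .
\]
If $0<\eps\le1$, and $v\in W(D)$ vanishes on $\{y=0\}$ and is a $\lambda$-subsolution in $D\cap\{y>\eps\}$, then
\begin{equation}\label{eq:local}
\int_Dv\phi\dd\omega\le\frac{C_0}\lambda\,\|\phi\|_{L^{p'}(D)}\|v\|_{L^p(D)}+C_1\sqrt\eps\,\|v\|_{W(D)} .
\end{equation}
The constant $C_1$ depends only on $n,m,L,A,\alpha,\lambda$ and $\phi$.
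\end{proposition}

To prove it we solve a variational problem on $\hD$. Fix $0\le b\in C_c^\infty(\{|\zeta-\zeta_0|<1/2\})$ with $\int b=1$, and set $\Phi(x,\zeta)=\phi(x)b(\zeta)$. Then $\overline\Phi=\phi$, and $\theta\ge1/2$ on $\supp\Phi$. For $\nu\in[0,1]$ let
\begin{gather*}
\Gamma_\nu(F)=|\hX F|^2+\nu|\nabla_\zeta F|^2,\qquad
\cE_\nu(F)=\int_{\hD}\big(\Gamma_\nu(F)+(\lambda+\theta^{-4})F^2\big),\\
J_\nu(F)=\cE_\nu(F)-2\langle\Phi,F\rangle .
\end{gather*}
Let $\cV$ be the closure of $C_c^\infty(\hD)$ in the norm $\cE_1^{1/2}$. For $\nu>0$ the functional $J_\nu$ has a unique minimizer $H\in\cV$, characterized by
\begin{equation}\label{eq:EL}
\cE_\nu(H,F)=\langle\Phi,F\rangle,\qquad F\in\cV .
\end{equation}
Since $J_\nu(|H|)\le J_\nu(H)$, we have $H\ge0$. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and put $\chi_s=\chi(\theta/s)$. Then $|\nabla\chi_s|\le C\theta^{-1}\mathbf 1_{\{\theta<2s\}}$.

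\begin{lemma}\label{lem:H}
There are structural constants $\lambda_0$ and $C$ such that, for $\lambda\ge\lambda_0$ and $\eps,\nu\in(0,1]$:
\begin{itemize}
\item[\textup{(a)}] $\|\theta^{-5}H\|_2\le C\lambda^{-1}\|\phi\|_2$ and $\int_{\hD}\theta^{-10}\,\Gamma_\nu(H)\le C\|\phi\|_2^2$;
\item[\textup{(b)}] if $\alpha=0$, then $H\le C\lambda^{-1}\|\phi\|_\infty\,\theta^4$;
\item[\textup{(c)}] $\|\nabla_\zeta H\|_2\le C\|\phi\|_2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $w=(\theta+s)^{-5}$ with $s>0$. Then $\Gamma_\nu(w)\le C\theta^{-2}w^2$, so $2\Gamma_\nu(w)\le(\theta^{-4}+\lambda/2)w^2$ if $\lambda_0$ is large. Taking $F=w^2H$ in \eqref{eq:EL} and using Young's inequality, we get
\[
\frac12\int_{\hD}w^2\,\Gamma_\nu(H)+\frac\lambda2\|wH\|_2^2\le\|w\Phi\|_2\|wH\|_2\le C\|\phi\|_2\|wH\|_2 .
\]
Both claims follow as $s\to0$.

(b) When $\alpha=0$ the operator associated with $\int\Gamma_\nu$ has bounded coefficients. Integrating by parts, for $0\le F\in C_c^\infty(\hD)$ and $\lambda_0$ large we find
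\[
\cE_\nu(\theta^4,F)\ge\int_{\hD}(\lambda\theta^4+1-C\theta^2)F\ge\frac\lambda2\int_{\hD}\theta^4F .
\]
Since $\theta^4$ has finite energy, this extends to $0\le F\in\cV$. Take $c=2\lambda^{-1}\|\theta^{-4}\Phi\|_\infty$ and $F=(H-c\theta^4)_+\in\cV$. Then \eqref{eq:EL} gives $\cE_\nu(F)=\cE_\nu(H-c\theta^4,F)\le0$, so $F=0$.

(c) Write $\partial_k=\partial_{\zeta_k}$, $U_k=\partial_kH$ and $U=\nabla_\zeta H$. The commutators
\[
R_{ik}=[\partial_k,\hX_i]=(\partial_kY_i)\cdot\nabla_\zeta
\]
contain only derivatives in $\zeta$, and they are skew-symmetric by \eqref{eq:divfree}.

We first note that $\chi_sU_k\in\cV$. Indeed, translations in $\zeta$ preserve both the measure and the set $\{y>0\}$. If $\partial_k^h$ is a difference quotient, $[\partial_k^h,\hX_i]F$ is bounded by a translate of $C|\nabla_\zeta F|$, which $\cE_\nu$ controls because $\nu>0$. Hence Nirenberg's test function $-\partial_k^{-h}(\chi_s^2\,\partial_k^hH)$ gives a bound on $\cE_\nu(\chi_s\partial_k^hH)$ that depends on $\nu$ and $s$ but is uniform as $h\to0$.

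To get a bound independent of $\nu$, test \eqref{eq:EL} with $-\partial_kF$, where $F\in C_c^\infty(\hD)$. Using $\hX_i\partial_k=\partial_k\hX_i-R_{ik}$ and integrating by parts in $\zeta$, we obtain
\[
\cE_\nu(U_k,F)=-\sum_i\int_{\hD}R_{ik}H\,\hX_iF+\int_{\hD}\Big(\sum_iR_{ik}\hX_iH-\partial_k(\theta^{-4})H+\partial_k\Phi\Big)F .
\]
Here $|R_{ik}H|\le C|U|$. Since $\partial_j\hX_iH=\hX_iU_j+R_{ij}H$, also $|R_{ik}\hX_iH|\le C(|\hX U|+|U|)$. By density we may take $F=\chi_s^2U_k$. Summing over $k$ gives
\[
\int_{\hD}\chi_s^2\Big(\frac12|\hX U|^2+\lambda|U|^2\Big)
\le C\int_{\hD}\chi_s^2|U|\big(|\hX U|+|U|+\theta^{-5}H+|\nabla_\zeta\Phi|\big)+C\int_{\hD}|\nabla\chi_s|^2|U|^2 .
\]
By Young's inequality and (a),
\[
(\lambda-C)\|\chi_sU\|_2^2\le C\|\phi\|_2^2+C\int_{\{\theta<2s\}}\theta^{-2}|U|^2 .
\]
For fixed $\nu>0$ the last integral tends to $0$ with $s$, again by (a). This proves (c).
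\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Constants denoted by $C'$ may depend on $\lambda$ and $\phi$ as well as on the structural data, but not on $\eps$ or $\nu$. Let $j=\inf_{\cV}J_0$, which is finite. Choose $F\in\cV$ with $J_0(F)\le j+\eps/2$, and then $\nu\in(0,1]$ with $J_\nu(F)\le j+\eps$. The minimizer $H$ of $J_\nu$ satisfies
\begin{equation}\label{eq:almost}
J_0(H)\le J_\nu(H)\le j+\eps .
\end{equation}

\emph{Step 1: averaging.} By Lemma~\ref{lem:lift}(i), averaging maps $\cV$ into $W_0(D)$, with $\|\overline F\|_W^2\le C\cE_0(F)$. Set
\[
h=\overline H,\qquad r=\overline{\theta^{-4}H}.
\]
By Lemma~\ref{lem:H}(a) and (b),
\begin{equation}\label{eq:r}
\|r\|_{L^{p'}(D)}\le C_0\lambda^{-1}\|\phi\|_{L^{p'}(D)} .
\end{equation}
Since $v$ vanishes on $\{y=0\}$, the function $v(x)\chi_s(x,\zeta)$ belongs to $\cV$. Insert it in \eqref{eq:EL}. The terms containing $\nabla\chi_s$ are bounded by
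\[
C\|v\|_2\Big(\int_{\{\theta<2s\}}\theta^{-2}\,\Gamma_\nu(H)\Big)^{1/2},
\]
which tends to $0$ with $s$. As $\hX v=Xv$ and $\nabla_\zeta v=0$, the limit is
\begin{equation}\label{eq:proj}
\int_Dv\phi\dd\omega=a_\lambda(v,h)+\int_Dvr\dd\omega .
\end{equation}

\emph{Step 2: truncation.} Now take $s=2c_0\eps$. By \eqref{eq:EL} and Lemma~\ref{lem:H}(a),
\[
J_\nu(\chi_sH)-J_\nu(H)=\cE_\nu\big((1-\chi_s)H\big)\le C'\int_{\{\theta<2s\}}\big(\Gamma_\nu(H)+\theta^{-4}H^2\big)\le C'\eps .
\]
By Lemma~\ref{lem:H}(a) and (c), the quantities $\cE_0(\chi_sH)$, $\|\nabla_\zeta(\chi_sH)\|_2$ and $\|\theta^{-5}\chi_sH\|_2$ are at most $C'$. In the product $\chi_sH$, replace $H$ by a nonnegative test function close to it in $\cV$. We obtain $0\le G\in C_c^\infty(\hD)$, supported in $\{\theta\ge2c_0\eps\}$, such that
\begin{equation}\label{eq:G}
J_0(G)\le j+C'\eps,\qquad \cE_0(G)+\|\nabla_\zeta G\|_2^2+\|\theta^{-5}G\|_2^2\le C' .
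\end{equation}

\emph{Step 3: translation.} Let $K=G\circ S$. By Lemma~\ref{lem:lift}(iii), on $\supp G$ we have
\[
\theta(x+\eps\eta,\zeta)\ge\tfrac12\theta(x,\zeta),\qquad \theta(x+\eps\eta,\zeta)^{-4}\le\theta^{-4}+C\eps\,\theta^{-5}.
\]
Hence $0\le K\in C_c^\infty(\hD\cap\{y>\eps\})$. Changing variables by $S$ and using Lemma~\ref{lem:lift}(ii) and (iii), we find
\[
\cE_0(K)\le(1+c_0\eps)\int_{\hD}\Big(\big(|\hX G|+c_0\eps|\nabla_\zeta G|\big)^2+(\lambda+\theta^{-4}+C\eps\theta^{-5})G^2\Big)\le\cE_0(G)+C'\eps .
\]
In both cases of the proposition, the product of $\phi$ with the density of $\omega$ extends to a Lipschitz function on $\R^n$. That density is also bounded below on $D$. Therefore $|\langle\Phi,K\rangle-\langle\Phi,G\rangle|\le C'\eps$, and \eqref{eq:G} gives $J_0(K)\le j+C'\eps$. Together with \eqref{eq:almost} and the parallelogram law, this yields
\[
\tfrac14\,\cE_0(H-K)=\tfrac12J_0(H)+\tfrac12J_0(K)-J_0\Big(\frac{H+K}2\Big)\le C'\eps .
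\]

\emph{Step 4: conclusion.} The average $k=\overline K$ is a nonnegative element of $C_c^\infty(D\cap\{y>\eps\})$, and $\|h-k\|_W\le C'\sqrt\eps$. Since $v$ is a $\lambda$-subsolution in this set, $a_\lambda(v,k)\le0$. Thus
\[
a_\lambda(v,h)\le a_\lambda(v,h-k)\le C'\sqrt\eps\,\|v\|_{W(D)} .
\]
Inserting this and \eqref{eq:r} in \eqref{eq:proj} proves \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first inequality in \eqref{eq:main} is obvious. For $\eps$ bounded away from zero, the second follows from (H3) with $k=0$. So let $\eps$ be small.

Choose finitely many charts in which $\Omega$ is a local model with $\alpha=0$ and $d\ge cy$ on $D$, and such that the balls $B_{1/4}$ cover $\overline\Omega$. Fix $\phi\in C_c^\infty(B_{1/2})$ with $0\le\phi\le1$ and $\phi=1$ on $B_{1/4}$. Let $0\le v\in W_0(\Omega)$ be a $\lambda$-subsolution in $\Omega_\eps$. We apply \eqref{eq:local} in each chart, with $p=1$ and with $\eps/c$ in place of $\eps$, and sum:
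\[
\|v\|_1\le C\lambda^{-1}\|v\|_1+C_\lambda\sqrt\eps\,\|v\|_W .
\]
Here $C$ does not depend on $\lambda$. We fix $\lambda$ so large that the first term on the right is absorbed, and get
\begin{equation}\label{eq:sub}
\|v\|_1\le C\sqrt\eps\,\|v\|_W .
\end{equation}

Let $k$ be the $a_\lambda$-orthogonal projection of $u$ onto $W_0(\Omega_\eps)$, and let $w=u-k$. Then $\Delta w=\lambda w$ in $\Omega_\eps$, so \eqref{eq:sub} applies to $|w|$. By (H3),
\[
\|w\|_W^2\le a_\lambda(w,w)=a_\lambda(u,w)=\int_\Omega(\lambda u-\Delta u)\,w\dd\omega\le C\sqrt\eps\,\|\Delta u\|_\infty\|w\|_W .
\]
This is \eqref{eq:main}.
\end{proof}

We will also use the theorem in dual form.

\begin{corollary}\label{cor:dual}
If $v\in W_0(\Omega)$ and $\Delta v=0$ in $\Omega_\eps$, then $\|v\|_1\le C\sqrt\eps\,\|Xv\|_2$.
\end{corollary}

\begin{proof}
Let $u\in W_0(\Omega)$ solve $-\Delta u=\operatorname{sgn}v$. For every $k\in C_c^\infty(\Omega_\eps)$ we have $\|v\|_1=\int_\Omega Xv\cdot X(u-k)\dd\omega$. Now apply \eqref{eq:main}.
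\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
Let $\Pi$ be the $a_0$-orthogonal projection onto $W_0(\Omega_\eps)$. Let $u$ belong to the span of the first $j$ eigenfunctions of $\Omega$, with $\|u\|_2=1$. Theorem~\ref{thm:main} and Corollary~\ref{cor:dual} give $\|u-\Pi u\|_1\le C_j\eps$. Hence
\[
\|\Pi u\|_2^2\ge1-2\|u\|_\infty\|u-\Pi u\|_1\ge1-C_j\eps,\qquad \|X\Pi u\|_2^2\le\mu_j(\Omega).
\]
The claim follows from the min--max principle.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Quantum confinement}\label{sec:esa}

We work under the hypotheses of Theorem~\ref{thm:esa}. Let $y>0$ be a smooth function on $M$ that equals $d$ near $\cZ$ and is constant outside a compact tubular neighborhood of $\cZ$. Set
\[
\psi=\big(y+|Xy|^2\big)^{1/2},\qquad t=\frac y{\psi^2}\in(0,1],\qquad \Lambda=\frac{\psi^2}{y^2}.
\]
The function $\psi$ is bounded, and it tends to zero exactly at the characteristic points of $\cZ$. Since $|X(\psi^2)|\le C|Xy|$, there is $c_1$ such that
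\begin{equation}\label{eq:psi}
|X\psi|\le c_1 .
\end{equation}
We also have the identities
\begin{equation}\label{eq:ids}
\frac1y=t\Lambda,\qquad \frac{|Xy|^2}{y^2}=(1-t)\Lambda,\qquad \frac1\psi=t\sqrt\Lambda .
\end{equation}
Hardy's inequality is effective where $t$ is small.

\begin{lemma}\label{lem:hardy}
There is $c_2>0$ such that, for every $v\in W(M)$ with compact support,
\begin{equation}\label{eq:hardy}
\int_M\big(|Xv|^2+Vv^2\big)\dd\omega\ge\int_M(1-c_2t)\,\Lambda\,v^2\dd\omega .
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis on $\omega$ gives $\Div_\omega(\nabla_Xy/y)=-(1+\alpha)|Xy|^2/y^2+O(1/y)$. Expanding $\int|Xv-\frac{1+\alpha}2\,v\,Xy/y|^2\ge0$ and using \eqref{eq:ids}, we obtain
\[
\int_M|Xv|^2\dd\omega\ge\int_M\Big(\frac{(1+\alpha)^2}4-Ct\Big)\Lambda\,v^2\dd\omega .
\]
By \eqref{eq:V} it remains to show that $\delta_{cc}^{-2}\ge(1-Ct)\Lambda$. Since $C$ may be enlarged, it suffices to do this at points where $t$ is small.

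From such a point follow the unit horizontal field $-\nabla_Xy/|Xy|$. Along this curve $|Xy|$ changes at a rate at most $c$, for a fixed constant $c$. After a time $\ell<|Xy|/c$ the function $y$ has therefore decreased by at least $|Xy|\ell-c\ell^2/2$, unless the curve has already reached $\cZ$. Here and below $y$, $|Xy|$ and $t$ are evaluated at the initial point. Take $\ell=(1+ct)\,y/|Xy|$. Since $y/|Xy|^2=t/(1-t)$, for small $t$ we have $\ell<|Xy|/c$ and $|Xy|\ell-c\ell^2/2\ge y$. Hence $\delta_{cc}\le\ell$, that is, $\delta_{cc}^{-2}\ge(1-t)(1+ct)^{-2}\Lambda$.
\end{proof}

Let $\lambda>0$, and let $u\in L^2(M,\omega)$ be a distributional solution of
\begin{equation}\label{eq:defect}
\Delta u=(V+\lambda)u\quad\text{in }M .
\end{equation}
By (H1), $u\in W_{\rm loc}(M)$. We call $\xi\ge0$ \emph{admissible} if it is bounded and locally Lipschitz on $M$, $|X\xi|$ is bounded, and $\xi\to0$ as $d\to0$.

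\begin{lemma}\label{lem:agmon}
If $\xi$ is admissible, then $\xi u\in W_0(M)$ and
\begin{equation}\label{eq:cacc}
a_\lambda(\xi u,\xi u)\le\int_Mu^2|X\xi|^2\dd\omega .
\end{equation}
Moreover, $\psi u\in W_0(M)$.
\end{lemma}

\begin{proof}
If $\xi$ has compact support in $M$, testing \eqref{eq:defect} with $\xi^2u$ gives
\begin{equation}\label{eq:ims}
\int_M\big(|X(\xi u)|^2+(V+\lambda)\xi^2u^2\big)\dd\omega=\int_Mu^2|X\xi|^2\dd\omega .
\end{equation}
For admissible $\xi$ we apply this to $\xi_j=(\xi-1/j)_+e_j$. Here $e_j=1$ if $M$ is relatively compact. Otherwise $e_j=(1-d_{cc}(q_0,\cdot)/j)_+$, where $d_{cc}$ is the Carnot--Carath\'eodory metric and $q_0$ is fixed. This function has compact support by completeness, and $|Xe_j|\le1/j$ by \cite{GN2}. Since $V\ge0$, weak compactness gives $\xi u\in W_0(M)$ and \eqref{eq:cacc}. If in addition $\Lambda\xi^2$ is bounded, then \eqref{eq:hardy}, \eqref{eq:ims} and dominated convergence give
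\begin{equation}\label{eq:agmon}
\int_M(1-c_2t)\,\Lambda\,\xi^2u^2\dd\omega\le\int_Mu^2|X\xi|^2\dd\omega .
\end{equation}

Let $c_3=3c_1+c_2$ and $\Theta(t)=t/(1+c_3t)$. For small $s>0$ set
\[
\xi^s=\psi\,\min\{1,\Theta(t)/\Theta(s)\}.
\]
Then $\xi^s\le C_s\psi t=C_s\Lambda^{-1/2}\le C_s\sqrt y$. By \eqref{eq:psi} and \eqref{eq:ids},
\[
|X\log\psi|\le c_1t\sqrt\Lambda,\qquad |X\log t|\le(1+2c_1t)\sqrt\Lambda .
\]
Therefore, on $\{t<s\}$ and for $s$ small,
\begin{equation}\label{eq:gradxi}
|X\log\xi^s|^2\le\Big(c_1t+\frac{1+2c_1t}{1+c_3t}\Big)^2\Lambda=\big(1-2c_2t+O(t^2)\big)\Lambda\le(1-c_2t)\Lambda .
\end{equation}
Almost everywhere on $\{t\ge s\}$ we have $|X\xi^s|\le c_1$. Thus $\xi^s$ is admissible and \eqref{eq:agmon} applies to it. By \eqref{eq:gradxi} we may discard $\{t<s\}$ from both sides. As $\Lambda\psi^2=t^{-2}$, what remains is
\[
\int_{\{t\ge s\}}(1-c_2t)\,\frac{u^2}{t^2}\dd\omega\le c_1^2\|u\|_2^2 .
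\]
Letting $s\to0$ shows that $u/t\in L^2(M,\omega)$. Finally, $|X\xi^s|\le c_1+1/t$ by \eqref{eq:gradxi}. By \eqref{eq:cacc} the functions $\xi^su$ are bounded in $W_0(M)$. They converge to $\psi u$ in $L^2$, so $\psi u\in W_0(M)$.
\end{proof}

Lemma~\ref{lem:agmon} still allows $u$ to have infinite energy at the characteristic set. Proposition~\ref{prop:local} rules this out.

\begin{proof}[Proof of Theorem~\ref{thm:esa}]
The operator $-\Delta+V$ is symmetric, nonnegative and real. By \cite[Theorem~X.26]{RS} it suffices to find one $\lambda>0$ for which every solution $u\in L^2(M,\omega)$ of \eqref{eq:defect} vanishes. Given such a solution, set
\[
v_\eps=\min\{1,\psi/\sqrt\eps\}\,|u|=\frac{|\psi u|}{\max\{\psi,\sqrt\eps\}} .
\]
By Lemma~\ref{lem:agmon}, $v_\eps\in W_0(M)$ and $\psi Xu\in L^2$. Since $\psi^2\ge y$, we have $v_\eps=|u|$ on $\{y>\eps\}$, so $v_\eps$ is a $\lambda$-subsolution there. Moreover
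\[
\sqrt\eps\,|Xv_\eps|\le\min\{\psi,\sqrt\eps\}\,|Xu|+c_1|u|\,\mathbf 1_{\{\psi<\sqrt\eps\}},
\]
and dominated convergence gives
\begin{equation}\label{eq:small}
\sqrt\eps\,\|v_\eps\|_W\to0\qquad\text{as }\eps\to0 .
\end{equation}

Take the signed Riemannian distance from $\cZ$ as last coordinate. After a dilation of the chart, which multiplies $y$ by a constant, each local side of $\cZ$ in $M$ is a local model with $\gamma=0$. Finitely many of the sets $D\cap B_{1/2}$ cover $\{y<y_0\}$ for some $y_0>0$. Let $\lambda$ exceed the constants $\lambda_0$ of these models. Apply \eqref{eq:local} with $p=2$ to $v_\eps$, and let $\eps\to0$. By \eqref{eq:small},
\[
\int_D|u|\phi\dd\omega\le C_0\lambda^{-1}\|\phi\|_2\|u\|_2,\qquad 0\le\phi\in C_c^\infty(D\cap B_{1/2}).
\]
Hence $\|u\|_{L^2(\{y<y_0\})}\le C\lambda^{-1}\|u\|_2$. On the other hand, \eqref{eq:cacc} with $\xi=\min\{1,y/y_0\}$ gives $\|u\|_{L^2(\{y\ge y_0\})}\le C\lambda^{-1/2}\|u\|_2$. Both constants are independent of $\lambda$ and $u$. For large $\lambda$ we conclude that $u=0$.
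\end{proof}

Corollary~\ref{cor:popp} is the case $V=0$, $\alpha\ge1$.

\begin{proof}[Proof of Corollary~\ref{cor:34}]
Sufficiency is Theorem~\ref{thm:esa} with $\alpha=0$. Let $0\le\kappa<3/4$, and let $a\in(-\frac12,0]$ solve $a(a-1)=\kappa$. By \eqref{eq:H}, the boundary has a non-characteristic point. Near it $\delta=\delta_{cc}$ is smooth up to the boundary and $|X\delta|=1$. This follows by solving the eikonal equation by characteristics, as in \cite[Proposition~3.1]{FPR}. Take a bump function $\xi_0$ supported near that point and equal to $1$ at it, and set
\[
\xi=\xi_0-\tfrac12\,\delta\,\big(2X\delta\cdot X\xi_0+\xi_0\Delta\delta\big).
\]
Then $2X\delta\cdot X\xi+\xi\Delta\delta=O(\delta)$. For $e\in\{a,1-a\}$ it follows that
\[
(\Delta-\kappa\delta^{-2})(\xi\delta^e)=e\,\delta^{e-1}\big(2X\delta\cdot X\xi+\xi\Delta\delta\big)+\delta^e\Delta\xi\in L^2(\Omega).
\]
So $u_1=\xi\delta^a$ and $u_2=\xi\delta^{1-a}$ lie in the domain of the adjoint. Since $\nabla_X\delta$ is transversal to $\partial\Omega$, the divergence theorem gives
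\[
\int_\Omega(u_1\Delta u_2-u_2\Delta u_1)\dd\omega=(1-2a)\int_\Omega\Div_\omega(\xi^2\nabla_X\delta)\dd\omega\ne0 .
\]
The adjoint is not symmetric, and the operator is not essentially self-adjoint.
\end{proof}

\subsection{Harmonic measure}\label{sec:hm}

In a local model with $\alpha=0$, the differential of $y$ does not depend on $x_n$. For $F$ continuous and compactly supported, Fubini's theorem therefore gives
\begin{equation}\label{eq:layer}
\lim_{\eps\to0}\frac1\eps\int_{\{0<y<\eps\}}F^2|Xy|^2\dd\omega=\int\big(F^2|Xy|^2e^f\big)(x',\gamma(x'))\dd x' .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:dahlberg}]
\emph{Step 1: the $L^2$ bound.} If $g$ vanishes near $\partial\Omega$, then $u_g=0$. By a partition of unity we may thus assume that $g$ is supported in one boundary chart. The function
\[
v=u_g-(1-y/\eps)_+\,g=(u_g-g)+\min\{1,y/\eps\}\,g
\]
belongs to $W_0(\Omega)$ and is harmonic in $\Omega_{C\eps}$. As $\eps\to0$ it converges to $u_g$ in $L^1$, and by \eqref{eq:layer}
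\[
\limsup_{\eps\to0}\ \eps\|Xv\|_2^2\le C\int_{\partial\Omega}g^2|X\nn|^2\dd\sigma .
\]
Corollary~\ref{cor:dual} now gives \eqref{eq:dirichlet}. By (H1), the functional $g\mapsto\int g\dd\hmeas_q$ is bounded in the norm of $L^2(|X\nn|^2\sigma)$. Hence $\hmeas_q=F|X\nn|^2\sigma$ with $F\in L^2(|X\nn|^2\sigma)$. So $\hmeas_q=P_q\sigma_X$, where $P_q=F|X\nn|\in L^2(\sigma)$.

\emph{Step 2: $\sigma_X$ is absolutely continuous with respect to $\hmeas_q$.} Suppose that a compact set $E\subset\partial\Omega$ has $\hmeas_q(E)=0$ and $\sigma_X(E)>0$. Choose smooth functions $0\le g_j\le1$ converging pointwise to $\mathbf 1_E$, and let $u_j=u_{g_j}$. Then $0\le u_j\le1$, and $u_j$ converges pointwise to a harmonic function that vanishes at $q$. By (H2), $u_j\to0$ in $\Omega$.

By the theorems of Rademacher and Lebesgue, there is a boundary chart centered at a point of $E$ with these properties: $\gamma(0)=0$, the function $\gamma$ is differentiable at $0$, the set $\{x':(x',\gamma(x'))\in E\}$ has density one at $0$, and
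\[
X\ell(0)\ne0,\qquad\text{where }\ \ell(x)=x_n-\nabla\gamma(0)\cdot x' .
\]
For small $r>0$ consider the rescaled data $X_i(rx)$, $f(rx)$ and $\gamma_r(x')=\gamma(rx')/r$. They form local models with the same constants $L$ and $A$. We denote the corresponding objects by $y_r$, $D_r$, $\omega_r$ and $\Delta_r$. The functions $u_j(r\,\cdot)$ are $\Delta_r$-harmonic in $D_r$.

Fix $\phi$ as in the proof of Theorem~\ref{thm:main}, and fix $\lambda\ge\lambda_0$ with $C_0/\lambda<4^{-n}$. Let $w_0=e^{-a\ell}$, where $a>0$ and $a^2|X\ell(0)|^2=2\lambda$. As $r\to0$, $\Delta_rw_0\to2\lambda w_0$ uniformly on $B_1$. So for small $r$ the function
\[
w=w_0-u_j(r\,\cdot)
\]
satisfies $\Delta_rw\ge\lambda w_0\ge\lambda w$ in $D_r$. Put $F=w_0-g_j(r\,\cdot)$. Then
\[
v=\big(w-(1-y_r/\eps)_+F\big)_+
\]
vanishes on $\{y_r=0\}$ and is a $\lambda$-subsolution in $D_r\cap\{y_r>\eps\}$. Apply \eqref{eq:local} with $p=1$, let $\eps\to0$ and use \eqref{eq:layer}:
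\[
\int_{D_r\cap B_{1/4}}w_+\dd\omega_r\le\frac{C_0}\lambda\int_{D_r}w_+\dd\omega_r+C\Big(\int_{|x'|<1}F(x',\gamma_r(x'))^2\dd x'\Big)^{1/2}.
\]
The constant $C$ is independent of $j$ and $r$, because Proposition~\ref{prop:local} does not involve \eqref{eq:H}.

As $j\to\infty$, we have $w\to w_0$ and $F\to w_0-\mathbf 1_E(r\,\cdot)$ boundedly. Next let $r\to0$. By differentiability, $w_0(x',\gamma_r(x'))\to1$ uniformly for $|x'|<1$. By the density property, the last integral then tends to zero. We are left with
\[
\int_{B_{1/4}\cap\{\ell>0\}}w_0\dd x\le\frac{C_0}\lambda\int_{B_1\cap\{\ell>0\}}w_0\dd x .
\]
Since $w_0(x/4)\ge w_0(x)$ on $\{\ell>0\}$, the left-hand side is at least $4^{-n}\int_{B_1\cap\{\ell>0\}}w_0\dd x$. This contradicts the choice of $\lambda$.
\end{proof}

\subsection{The Heisenberg group}\label{sec:heis}

We end with the two examples announced in the introduction. On $\mathbb H^1=\R^2_z\times\R_t$ take Lebesgue measure and
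\[
X_1=\partial_{z_1}+2z_2\partial_t,\qquad X_2=\partial_{z_2}-2z_1\partial_t .
\]
Both examples use the paraboloids $\mathcal C_a=\{t>-a|z|^2\}$ studied by Jerison \cite{Jerison}. They are invariant under the dilations $(z,t)\mapsto(rz,r^2t)$, and the origin is a characteristic point. We let $\Omega^a\subset\mathcal C_a$ be a bounded smooth domain that coincides with $\mathcal C_a$ in a neighborhood $U$ of the origin.

\begin{proposition}\label{prop:heis}
\begin{itemize}
\item[\textup{(i)}] For every $c>0$ there is $a$ such that, whatever the value of $C$, the inequality
\[
\int|Xu|^2+C\int u^2\ge c\int\frac{u^2}{\delta_{cc}^2}
\]
fails for some $u\in C_c^\infty(\Omega^a)$.
\item[\textup{(ii)}] For every $p>2$ there are $a$ and $q\in\Omega^a$ such that $P_q\notin L^p(\partial\Omega^a,\sigma)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $u=\varphi(|z|)h(t)$, with $\varphi\in C_c^\infty(0,1)$ and $0\ne h\in C_c^\infty(-2,-1)$. Then $|Xu|^2=\varphi'^2h^2+4|z|^2\varphi^2h'^2$. Using a logarithmic cut-off at $z=0$, we can keep $\int|Xu|^2$ bounded while $\int u^2/|z|^2\to\infty$. Fix $u$ such that $\int|Xu|^2<c\int u^2/|z|^2$, and then $a$ so large that $\supp u\subset\mathcal C_a$.

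The segment from $(z,t)$ to $(0,t)$ is horizontal, and it ends outside $\mathcal C_a$ if $t<0$. Hence $\delta_{cc}\le|z|$ on $\Omega^a\cap\{t<0\}$. Dilating $u$ towards the origin puts its support in $\Omega^a$ and makes the term $C\int u^2$ negligible.

(ii) We may assume $p<\infty$. On functions of $R=|z|^2$ and $t$ one has $\Delta=4R(\partial_R^2+R^{-1}\partial_R+\partial_t^2)$, a multiple of the axially symmetric Laplacian of $\R^3$. Fix $\beta>0$ with $2\beta<1-2/p$. With $\rho=(|z|^4+t^2)^{1/4}$ and $\mathsf P_\beta$ the Legendre function,
\[
v=\rho^{-2-2\beta}\,\mathsf P_\beta(t/\rho^2)
\]
is smooth and harmonic outside the half-line $\{z=0,\ t\le0\}$. Since $0<\beta<1$, we have $\mathsf P_\beta(1)=1$ and $\mathsf P_\beta\to-\infty$ at $-1$. The largest zero of $\mathsf P_\beta$ in $(-1,1)$ therefore determines $a\in\R$ such that $v>0$ in $\mathcal C_a$ and $v=0$ on $\partial\mathcal C_a\setminus\{0\}$.

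The translate $v_s(z,t)=v(z,t+s^2)$ is smooth on $\overline{\mathcal C_a}$, so $v_s(q)=\int v_s\dd\hmeas_q$ for $q\in\Omega^a$. By homogeneity and the mean value theorem in $t$, on $\partial\mathcal C_a$ we have
\[
0\le v_s\le Cs^2(|z|+s)^{-4-2\beta},\qquad |X\nn|\le C|z| .
\]
Hence $\|v_s|X\nn|\|_{L^{p'}(\partial\Omega^a\cap U,\sigma)}\le Cs^{1-2/p-2\beta}$, which tends to $0$ with $s$. If $P_q\in L^p(\sigma)$ for all $q$, H\"older's inequality gives in the limit
\[
v(q)=\int_{\partial\Omega^a\setminus U}v\dd\hmeas_q\le\sup_{\partial\Omega^a\setminus U}v\qquad\text{for all }q\in\Omega^a .
\]
This is impossible, because $v(0,t)=t^{-1-\beta}$ for $t>0$.
\end{proof}

An unweighted Hardy inequality with constant $c$, inserted in the Agmon argument, gives essential self-adjointness for $\kappa\ge1-c$. By part (i), that argument cannot reach any $\kappa<1$ on all smooth domains of $\mathbb H^1$, whereas Corollary~\ref{cor:34} shows that the threshold is $3/4$ on each of them.

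\begin{thebibliography}{99}

\bibitem{ABFP} R.~Adami, U.~Boscain, V.~Franceschi, D.~Prandi. Point interactions for 3D sub-Laplacians. \emph{Ann. Inst. H. Poincar\'e C} 38 (2021), 1095--1113.

\bibitem{BCX} H.~Bahouri, J.-Y.~Chemin, C.-J.~Xu. Trace and trace lifting theorems in weighted Sobolev spaces. \emph{J. Inst. Math. Jussieu} 4 (2005), 509--552.

\bibitem{Balogh} Z.~M.~Balogh. Size of characteristic sets and functions with prescribed gradient. \emph{J. Reine Angew. Math.} 564 (2003), 63--83.

\bibitem{BKS} G.~Ben Arous, S.~Kusuoka, D.~W.~Stroock. The Poisson kernel for certain degenerate elliptic operators. \emph{J. Funct. Anal.} 56 (1984), 171--209.

\bibitem{Bony} J.-M.~Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier} 19 (1969), 277--304.

\bibitem{BL} U.~Boscain, C.~Laurent. The Laplace--Beltrami operator in almost-Riemannian geometry. \emph{Ann. Inst. Fourier} 63 (2013), 1739--1770.

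\bibitem{CGN1} L.~Capogna, N.~Garofalo, D.-M.~Nhieu. Properties of harmonic measures in the Dirichlet problem for nilpotent Lie groups of Heisenberg type. \emph{Amer. J. Math.} 124 (2002), 273--306.

\bibitem{CGN2} L.~Capogna, N.~Garofalo, D.-M.~Nhieu. Mutual absolute continuity of harmonic and surface measures for H\"ormander type operators. \emph{Proc. Sympos. Pure Math.} 79 (2008), 49--100.

\bibitem{Dahlberg} B.~E.~J.~Dahlberg. Estimates of harmonic measure. \emph{Arch. Rational Mech. Anal.} 65 (1977), 275--288.

\bibitem{DFFP} L.~D'Arca, L.~Fanelli, V.~Franceschi, D.~Prandi. Unweighted Hardy inequalities on the Heisenberg group and in step-two Carnot groups. arXiv:2603.04086 (2026).

\bibitem{Davies} E.~B.~Davies. Sharp boundary estimates for elliptic operators. \emph{Math. Proc. Cambridge Philos. Soc.} 129 (2000), 165--178.

\bibitem{Derridj} M.~Derridj. Sur un th\'eor\`eme de traces. \emph{Ann. Inst. Fourier} 22 (1972), no.~2, 73--83.

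\bibitem{FP} V.~Franceschi, D.~Prandi. Hardy-type inequalities for the Carnot--Carath\'eodory distance in the Heisenberg group. \emph{J. Geom. Anal.} 31 (2021), 2455--2480.

\bibitem{FPR} V.~Franceschi, D.~Prandi, L.~Rizzi. On the essential self-adjointness of singular sub-Laplacians. \emph{Potential Anal.} 53 (2020), 89--112.

\bibitem{FPR2} V.~Franceschi, D.~Prandi, L.~Rizzi. Recent results on the essential self-adjointness of sub-Laplacians, with some remarks on the presence of characteristic points. \emph{S\'emin. Th\'eor. Spectr. G\'eom.} 33 (2015--2016).

\bibitem{GM} M.~Gallone, A.~Michelangeli. \emph{Self-Adjoint Extension Schemes and Modern Applications to Quantum Hamiltonians}. Springer, 2023. arXiv:2201.10205.

\bibitem{GL} N.~Garofalo, E.~Lanconelli. Frequency functions on the Heisenberg group, the uncertainty principle and unique continuation. \emph{Ann. Inst. Fourier} 40 (1990), 313--356.

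\bibitem{GN1} N.~Garofalo, D.-M.~Nhieu. Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces. \emph{Comm. Pure Appl. Math.} 49 (1996), 1081--1144.

\bibitem{GN2} N.~Garofalo, D.-M.~Nhieu. Lipschitz continuity, global smooth approximations and extension theorems for Sobolev functions in Carnot--Carath\'eodory spaces. \emph{J. Anal. Math.} 74 (1998), 67--97.

\bibitem{GV} N.~Garofalo, D.~Vassilev. Regularity near the characteristic set in the non-linear Dirichlet problem and conformal geometry of sub-Laplacians on Carnot groups. \emph{Math. Ann.} 318 (2000), 453--516.

\bibitem{Hormander} L.~H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.} 119 (1967), 147--171.

\bibitem{Jerison} D.~Jerison. The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, II. \emph{J. Funct. Anal.} 43 (1981), 224--257.

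\bibitem{JK} D.~Jerison, C.~E.~Kenig. An identity with applications to harmonic measure. \emph{Bull. Amer. Math. Soc.} 2 (1980), 447--451.

\bibitem{Kunita} H.~Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{NN} G.~Nenciu, I.~Nenciu. On confining potentials and essential self-adjointness for Schr\"odinger operators on bounded domains in $\R^n$. \emph{Ann. Henri Poincar\'e} 10 (2009), 377--394.

\bibitem{OV} T.~Orponen, M.~Villa. Sub-elliptic boundary value problems in flag domains. \emph{Adv. Calc. Var.} 16 (2023).

\bibitem{PRS} D.~Prandi, L.~Rizzi, M.~Seri. Quantum confinement on non-complete Riemannian manifolds. \emph{J. Spectr. Theory} 8 (2018), 1221--1280.

\bibitem{RS} M.~Reed, B.~Simon. \emph{Methods of Modern Mathematical Physics II: Fourier Analysis, Self-Adjointness}. Academic Press, 1975.

\bibitem{RoSt} L.~P.~Rothschild, E.~M.~Stein. Hypoelliptic differential operators and nilpotent groups. \emph{Acta Math.} 137 (1976), 247--320.

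\bibitem{Savare} G.~Savar\'e. Regularity results for elliptic equations in Lipschitz domains. \emph{J. Funct. Anal.} 152 (1998), 176--201.

\bibitem{SS} G.~Savar\'e, G.~Schimperna. Domain perturbations and estimates for the solutions of second order elliptic equations. \emph{J. Math. Pures Appl.} 81 (2002), 1071--1112.

\end{thebibliography}
\end{document}
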